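# Smooth Obstructions to Symplectic Geometric Boundedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask which open manifolds carry a geometrically bounded symplectic form when neither the form nor the almost complex structure is prescribed. We find obstructions in dimension four. There is no such form on $\mathbb R^4\setminus\{0\}$, on a punctured K3 surface, or on certain exotic copies of $\mathbb R^4$. We determine which plane bundles over surfaces carry one and, up to homeomorphism, which punctured closed four-manifolds do. The proofs parallel Groman's method of counting and confinement, with Seiberg–Witten monopoles in place of holomorphic discs.

## 1 Introduction

Every open manifold has a complete metric of bounded geometry [Gre], and every open almost complex manifold has a symplectic form [Gv]. Holomorphic curve theory needs the two structures together. As in [Gro], we call a symplectic form $\omega$ *geometrically bounded* if, for some compatible $J$, the metric $\omega(\cdot,J\cdot)$ is complete, has sectional curvature b above and below, and has positive injectivity radius.

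### 1.1 The results

Groman [Gro] studies when a given $\omega$ admits such a $J$, and when a given $J$ admits such an $\omega$. We fix only the smooth manifold.

**Question 1.1.** Does every open manifold with a symplectic form also have a geometrically bounded one?

This question arises in deciding which manifolds are leaves of symplectic foliations. Gironella and Toussaint [GT] show that leaves are geometrically bounded. They also construct geometrically bounded forms from exhaustions by convex domains. Their examples of non-leaves carry such forms, and to our knowledge no counterexample to Question 1.1 was known. We give three kinds.

**Theorem 1.2.** *Let $X$ be a closed connected oriented smooth $4$-manifold, and let $k\ge1$. Suppose the complement of $k$ points in $X$ has a geometrically bounded symplectic form inducing its orientation. Then $k=1$, and $X$ is homeomorphic to $S^4$ or to a connected sum of copies of $\overline{\mathbb{CP}}{}^2$.*

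Blow-ups of $\mathbb C^2$ realize all these homeomorphism types. The theorem excludes $\mathbb R^4\setminus\{0\}$ and the punctured $S^2\times S^2$, $T^4$ and K3 surface, with either orientation. All of these carry Kähler forms.

**Theorem 1.3.** *The total space of a complex line bundle of degree $d$ over a closed surface of genus $h$ has a geometrically bounded symplectic form inducing its orientation if and only if $d\le\max(2h-2,0)$.*

Let $\operatorname{Rad}(V)\subset H_2(V;\mathbb R)$ denote the radical of the intersection form of an oriented $4$-manifold $V$.

**Theorem 1.4.** *Every connected noncompact oriented topological $4$-manifold $M$ with $\operatorname{Rad}(M)=0$ has a smooth structure carrying no geometrically bounded symplectic form, for either orientation. In particular, some exotic $\mathbb R^4$ has this property.*

These results follow from two statements about symplectic $4$-manifolds $(W,\omega)$ satisfying
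$$\omega\ \text{vanishes on}\ \operatorname{Rad}(W).\tag{R}$$
Condition (R) holds if $\omega$ is exact or if the intersection form is nondegenerate. In the next two theorems, $W,W_1,W_2$ are connected, noncompact, geometrically bounded symplectic $4$-manifolds satisfying (R).

**Theorem 1.5.** *In every smooth connected sum decomposition of $W$, one summand is closed and has $b^+=0$.*

**Theorem 1.6.** *Let $V=W$ or $V=W_1\#W_2$. In the second case put $c_1(V)=c_1(W_1)+c_1(W_2)$. Let $\Sigma\subset V$ be a smoothly embedded closed connected oriented surface of genus $h$, with $\Sigma\cdot\Sigma\ge0$ and $[\Sigma]\notin\operatorname{Rad}(V)$. Then*
$$\Sigma\cdot\Sigma+|c_1(V)\cdot\Sigma|\le\max(2h-2,0).$$

**Remark 1.7.** A manifold with no geometrically bounded form cannot cover a closed symplectic manifold. It is not a leaf of a symplectic foliation of a closed manifold, in any codimension. It has no complete Kähler metric of bounded geometry for any complex structure.

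### 1.2 The monopole mechanism and the surface case

For surfaces the answer to Question 1.1 is yes: take the area form of a metric of bounded geometry. So four is the first dimension in which an obstruction can occur.

Our method parallels that of [Gro]. There, a count of meridian discs equals one for a convenient almost complex structure. Geometric boundedness confines the discs to an a priori neighbourhood of a compact set. The count survives a change of the structure, and a contradiction follows from a structure for which no confined disc can exist.

When $\omega$ is unknown, there is no symplectic hypersurface to supply a meridian. We count Seiberg–Witten monopoles with Taubes' perturbation instead. His canonical solution, which we call the *vacuum*, replaces the disc. Our confinement estimate is Lemma 2.5: a monopole of bounded energy is close to the vacuum beyond an a priori distance from the region where the equations have been changed. This lets us change the metric on a compact set at will.

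### 1.3 Earlier work and further questions

The closest analytic precedent is the work of Kronheimer and Mrowka [KM97] on almost Kähler ends whose geometry flattens out at infinity, such as cones over contact manifolds. Here the geometry is only bounded. Lemma 2.1 is a form of Taubes' uniqueness argument [Ta].

Given compactness, we stretch necks as in [KM94] and [Sa], and pass to covers as in [KMT]. The nonvanishing for connected sums is modelled on Bauer's theorem [Ba]. Its use for slice knots follows Iida, Mukherjee and Taniguchi [IMT]. For Stein domains the adjunction inequality is known [LM]. The construction of exotic $\mathbb R^4$'s from topologically slice knots is classical [GS].

We use both curvature bounds. Our results do not cover tameness with respect to an auxiliary metric, or the normalized completeness of [Gro].

**Question 1.8.** Do the theorems hold for these weaker notions? Can (R) be dropped? Is there any obstruction in higher dimensions?

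## 2 Proofs

### 2.1 The vacuum

From now on $(W,\omega)$ is geometrically bounded, satisfies (R), and has one or two components, each noncompact. By Proposition 3.1 we may assume that all covariant derivatives of $J$ and of the curvature of $g=\omega(\cdot,J\cdot)$ are bounded. We also take $J$ standard on a Darboux ball in each component.

We use the Clifford conventions of [KM07]. Put $q(\Phi)=\Phi\Phi^*-\frac12|\Phi|^2$. For Hermitian endomorphisms put $|X|^2=\operatorname{tr}X^2$. Then $|\rho(\sigma)|^2=4|\sigma|^2$ for imaginary self-dual forms $\sigma$.

The canonical spin$^c$ structure has a unit spinor $\Phi_0$ with $q(\Phi_0)=\frac i4\rho(\omega)$. There is a unique spin$^c$ connection $A_0$ with $\nabla\Phi_0\perp\Phi_0$. Since $d\omega=0$, we have $D_{A_0}\Phi_0=0$ [Ta]. The vacuum is $(A_0,\Phi_0)$.

Write $\nabla_{A_0}=\hat\nabla+B$, where $\hat\nabla$ preserves $S^+=\mathbb C\Phi_0\oplus\Phi_0^\perp$ and $B$ interchanges the summands. Twist by a Hermitian line bundle with connection $a$ and curvature $F$. The Weitzenböck formula gives
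$$P:=D_a^*D_a-\hat\nabla_a^*\hat\nabla_a-\rho(F^+)=-2\sum_jB_j\hat\nabla_{a,j}+T,$$
where the endomorphism $T$ does not depend on the twist. Applying this to $\Phi_0$ shows that $T\Phi_0=0$.

Multiply $\omega$ and $g$ by a large constant. We may then assume that $|\nabla\Phi_0|\le\frac18$ and $|T|\le\frac18$, that the injectivity radius exceeds $2$, and that the Darboux balls have radius at least $5$.

For a twisted spinor $\Phi=\alpha\Phi_0+\beta$ with $\beta\perp\Phi_0$, put $m=q(\Phi)-q(\Phi_0)$. Then
$$|m|^2=\tfrac12(1-|\alpha|^2)^2+(1+|\alpha|^2)|\beta|^2+\tfrac12|\beta|^4.\tag{2.1}$$
Define the *energy density* and the *defect* by
$$e=|\hat\nabla_a\Phi|^2+|m|^2+|F|^2,\qquad f=|D_a\Phi|^2+\tfrac12|\rho(F^+)-m|^2.$$
Pointwise, $f\le Ce$. Writing $q(\Phi)=m+q(\Phi_0)$ gives the identity
$$\langle\rho(F^+)\Phi,\Phi\rangle=2|F^+|^2+\tfrac12|m|^2-\tfrac12|\rho(F^+)-m|^2-*(iF\wedge\omega).\tag{2.2}$$

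**Lemma 2.1.**

1. *If $F$, $\beta$ and $\hat\nabla_a\Phi$ have compact support, then*
$$\int|D_a\Phi|^2\ge\int\Big(\tfrac12|\hat\nabla_a\Phi|^2-\tfrac14|\beta|^2+\langle\rho(F^+)\Phi,\Phi\rangle\Big).$$
2. *If $e$ has compact support, then $\frac14\int e\le\int f+\int iF\wedge\omega+\int F\wedge F$.*
3. *If the line bundle is trivial and $(a,\Phi-\Phi_0)\in L^2_5$, then $\int e\le4\int f$.*

*Proof.* The operator $P$ is formally self-adjoint. The spinor $P(\alpha\Phi_0)$ is orthogonal to $\Phi_0$ and has norm at most $\frac14|\nabla_a\alpha|$. Also $\langle P\beta,\beta\rangle=\langle T\beta,\beta\rangle$. Hence
$$\Big|\int\langle P\Phi,\Phi\rangle\Big|\le\int\Big(\tfrac12|\nabla_a\alpha||\beta|+\tfrac18|\beta|^2\Big)\le\int\Big(\tfrac12|\nabla_a\alpha|^2+\tfrac14|\beta|^2\Big).$$
This proves (1). For (2), use (2.2), the bound $|\beta|\le|m|$, and $2|F^+|^2=|F|^2-*(F\wedge F)$. For (3), approximate $(a,\Phi-\Phi_0)$ by compactly supported pairs. For these, both topological terms in (2) vanish. ∎

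### 2.2 Energy confinement for monopoles

**Definition 2.2.** A connected oriented spin$^c$ $4$-manifold $V$ is *modelled on $W$* if, outside a compact set, it is identified as a spin$^c$ manifold with a union of components of the complement of a compact set in $W$.

*Data* on $V$ consist of a metric and an imaginary $2$-form $\eta$ which are *standard* outside a compact set. Standard means equal to $g$ and $\eta_0=\frac12F_{A_0^t}-\frac i4\omega$. Here $A^t$ denotes the connection induced by $A$ on $\det S^+$.

We identify the spinor bundles of different metrics in the usual way. Fix a smooth pair $(A_*,\Phi_*)$ equal to the vacuum outside a compact set. A *configuration* is a pair $(A,\Phi)=(A_*+a,\Phi_*+\phi)$ with $(a,\phi)\in L^2_5$. It is a *monopole* if
$$\tfrac12\rho(F_{A^t}^+)-\rho(\eta^+)=q(\Phi),\qquad D_A\Phi=0.\tag{2.3}$$
Where the data are standard, these equations say that $f=0$. The gauge group $\mathcal G$ consists of the maps $u\colon V\to S^1$ with $u-1\in L^2_6$.

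A monopole satisfies
$$\tfrac12d^*d|\Phi|^2+|\nabla_A\Phi|^2+\tfrac s4|\Phi|^2+\tfrac12|\Phi|^4+\langle\rho(\eta^+)\Phi,\Phi\rangle=0,\tag{2.4}$$
where $s$ is the scalar curvature. Since $|\Phi|\to1$ at infinity, the maximum principle bounds $|\Phi|$ in terms of $\inf s$ and $\sup|\eta|$.

Fix a smooth proper function $\varrho\colon V\to[0,\infty)$ with $|d\varrho|\le1$ outside a compact set.

**Lemma 2.3.** *For every compact $K\subset V$, some closed $2$-form on $V$ vanishes on $K$ and equals $\omega$ outside a compact set.*

*Proof.* It suffices to treat $V=W$ and a smooth compact domain $K$. By Poincaré duality, a class in $H^2(K;\mathbb R)$ extends to a compactly supported class if and only if it annihilates the classes of $H_2(K;\mathbb R)$ that map into the radical. By (R), $[\omega]|_K$ extends. After correcting by an exact form, we obtain a compactly supported closed form $\omega_1$ equal to $\omega$ on $K$. Take $\omega-\omega_1$. ∎

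**Lemma 2.4 (local estimate).** *Suppose the data are standard on a unit ball $U$, and a monopole satisfies $|\Phi|\le\Lambda$ and $\int_Ue\le\Lambda$. Then in a suitable gauge on $U$,*
$$\|(a,\Phi-\Phi_0)\|^2_{C^j(\frac12U)}\le C(j,\Lambda)\int_Ue\qquad\text{for all }j.$$

*Proof.* Choose the gauge in which $d^*a=0$ and the normal component of $a$ vanishes on $\partial U$. Then $\|a\|_{L^2_1}\le C\|da\|_{L^2}$. By a constant gauge transformation, make the mean of $\alpha$ nonnegative. Since $d\alpha=\nabla_a\alpha-a\alpha$, the Poincaré inequality and (2.1) give $\|(a,\Phi-\Phi_0)\|^2_{L^2}\le C\int_Ue$.

The form $(d^*+d^+)a$ is bounded, so elliptic bootstrapping bounds all derivatives on $\frac34U$. There $(a,\Phi-\Phi_0)$ solves a homogeneous linear elliptic system with uniformly bounded smooth coefficients. The interior estimate for this system proves the claim. ∎

Where $|\alpha|\ge\frac12$, there is a unique gauge in which $\alpha>0$. We call it the *unitary gauge* and write the configuration in it as $(a',\Phi_0+\phi')$. If $|\Phi|\le\Lambda$, then pointwise
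$$|a'|+|da'|+|\phi'|+|\hat\nabla\phi'|\le C\sqrt e.\tag{2.5}$$

**Lemma 2.5 (confinement).** *Fix a compact $K\subset V$ and $\Lambda,\delta>0$. There is an $R$ with the following property. If a monopole for data standard outside $K$ satisfies $|\Phi|\le\Lambda$ and $\int_{V\setminus K}e\le\Lambda$, then $\int_{\varrho\ge R}e\le\delta$. The radius $R$ does not depend on the data inside $K$.*

*Proof.* Step 1: *A gap.* Choose $R_0$ large, with $K\subset\{\varrho<R_0\}$. By Lemma 2.3, choose inductively $R_{i+1}>R_i+4$ and closed forms $\omega_i$ such that
$$\omega_i=0\ \text{on }\{\varrho\le R_i+2\},\qquad\omega_i=\omega\ \text{on }\{\varrho\ge R_{i+1}-2\}.$$
Among the first $n$ shells $\{R_i\le\varrho<R_{i+1}\}$, one has energy at most $\Lambda/n$. For large $n$, Lemma 2.4 gives $|\alpha|\ge\frac12$ on
$$G=\{R_i+1\le\varrho\le R_{i+1}-1\}.$$
Take $L>R_n$ so large that $|\alpha-1|\le\frac12$ on $\{\varrho\ge L\}$.

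Step 2: *Cutting.* Choose a cutoff $\chi$ with $|d\chi|\le2$ such that:

- $\chi=1$ on $\{\varrho\le R_i+1\}$ and on $\{R_{i+1}-1\le\varrho\le L\}$;
- $\chi=0$ on $\{R_i+2\le\varrho\le R_{i+1}-2\}$ and on $\{\varrho\ge L+1\}$.

Where $\chi\ne1$, replace the monopole in unitary gauge by $(\chi a',\Phi_0+\chi\phi')$. The curvature $da$ is replaced by
$$d\big(a-(1-\chi)a'\big)=F_{\rm in}+F_{\rm out}.$$
The two summands are closed, and are supported in $\{\varrho\le R_i+2\}$ and $\{R_{i+1}-2\le\varrho\le L+1\}$ respectively. On $\{\varrho\ge L\}$ we have $a-a'=-i\,d\arg\alpha$, with $\arg\alpha$ single valued. Therefore $F_{\rm in}+F_{\rm out}$ has a compactly supported primitive, and
$$\int F_{\rm out}\wedge\omega=\int(F_{\rm in}+F_{\rm out})\wedge\omega_i=0,\qquad\int F_{\rm out}\wedge F_{\rm out}=\int(F_{\rm in}+F_{\rm out})\wedge F_{\rm out}=0.$$

Step 3: *The outer part.* Extend the outer part of the cut configuration by the vacuum to all of $W$. It lives on a line bundle with curvature $F_{\rm out}$. Its defect is supported where $d\chi\ne0$, and there it is at most $Ce$ by (2.5). Lemma 2.1(2) gives
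$$\int_{R_{i+1}-1\le\varrho\le L}e\le C\int_Ge+C\int_{L\le\varrho\le L+1}e.$$
Letting $L\to\infty$, we obtain $\int_{\varrho\ge R_n}e\le C\Lambda/n$. Take $n$ large and $R=R_n$. ∎

Next we bound the energy. A *compact family* of data is a $C^\infty$-compact set of data, all standard outside one compact set.

**Lemma 2.6 (energy bound).** *Let $N\subset V$ be a compact domain, possibly empty. Assume $F_{A_*^t}|_N$ extends to a compactly supported closed form $F_1$. Consider data whose restrictions to $V\setminus N$ come from a compact family, and monopoles with $|\Phi|\le\Lambda$. There are a compact set $K$ and a constant $C$, independent of the data in $N$, such that*
$$\int_N|F_{A^t}|^2+\int_{V\setminus N}|da|^2\le C+2\int_N|F_{A^t}^+|^2,\qquad\int_{V\setminus K}e\le C+C\int_{V\setminus N}|da|^2.$$

*Proof.* Let $K_0\supset N$ be a compact set outside which the data are standard and $(A_*,\Phi_*)$ is the vacuum. Lemma 2.3 gives a closed form $\omega'$ vanishing on $N$ and equal to $\omega$ at infinity. Choose a compact $K$ containing a neighbourhood of $K_0$, outside which $F_1=0$ and $\omega'=\omega$. Let $\chi$ vanish near $K_0$ and equal $1$ outside $K$.

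Approximate $(a,\phi)$ in $L^2_5$ by compactly supported pairs $(a_n,\phi_n)$ that agree with it on $K$. Apply Lemma 2.1(1) to the spinor $\chi(\Phi_*+\phi_n)$ and the connection $a_n$. The left side tends to $\int|d\chi|^2|\Phi|^2\le C$. On $K\setminus K_0$ the integrand on the right is bounded below, because $\Phi$ and $d^+a$ are bounded. Outside $K$ use (2.2) and
$$\int_{V\setminus K}da_n\wedge\omega=-\int_{K\setminus N}da\wedge\omega'.$$
In the limit we obtain
$$\int_{V\setminus K}\Big(\tfrac12|\hat\nabla_a\Phi|^2+\tfrac14|m|^2+2|d^+a|^2\Big)\le C+C\|da\|_{L^2(K\setminus N)}.\tag{2.6}$$
This gives the second inequality.

Put $H=F_1+2da$. Since $\int H\wedge H=\int F_1\wedge F_1$, we have $\int|H|^2\le2\int|H^+|^2+C$. On $N$ we have $H=F_{A^t}$, and outside $K$ we have $H=2da$. On $K\setminus N$ the forms $H^+$ and $F_1$ are bounded. Together with (2.6), this gives
$$\int_N|F_{A^t}|^2+2\int_{V\setminus N}|da|^2\le2\int_N|F^+_{A^t}|^2+C+C\|da\|_{L^2(K\setminus N)}.$$
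Absorbing the last term proves the first inequality. ∎

**Proposition 2.7.** *Over a compact family of data, the space of monopoles modulo $\mathcal G$ is compact.*

*Proof.* Let $x_n$ be monopoles for convergent data. Equation (2.4) bounds the spinors. Lemma 2.6 with $N=\emptyset$ bounds $\|da_n\|_{L^2}$ and the energy outside a compact set. Use Coulomb gauges on small balls, as in Lemma 2.4, and patch them as in [DK, §4.4]. After passing to a subsequence, we obtain gauge transformations $w_n$ such that $w_nx_n$ converges smoothly on compact sets.

By Lemmas 2.4 and 2.5, there is an $R$ with $|\alpha_n|\ge\frac12$ on $\{\varrho\ge R\}$. Put $v_n=\alpha_n/|\alpha_n|$ there, so that $v_n^{-1}x_n$ is in unitary gauge. Sum Lemma 2.4 over a cover by balls with bounded multiplicity and apply Lemma 2.5. This shows that the $L^2_5$ tails of $v_n^{-1}x_n$ are uniformly small. Hence this sequence converges in $L^2_5(\{\varrho\ge R\})$. Moreover $v_n-1\in L^2_6$, because $v_n^{-1}dv_n=a_n'-a_n$.

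On $\{R\le\varrho\le R+1\}$ the maps $w_nv_n$ converge smoothly, being the phases of $w_n\alpha_n$. So for $n\ge n_0$ we can write $w_nv_n=w_{n_0}v_{n_0}e^{\xi_n}$ with $\xi_n$ convergent. Let $\chi$ pass from $0$ to $1$ across this shell, and set
$$u_n=w_{n_0}^{-1}w_ne^{-\chi\xi_n}\ \text{ on }\{\varrho\le R+1\},\qquad u_n=v_{n_0}v_n^{-1}\ \text{ on }\{\varrho\ge R+1\}.$$
Then $u_n\in\mathcal G$, and $u_nx_n$ converges in $L^2_5$. ∎

### 2.3 Counting monopoles

Let $\mathcal D_x\colon L^2_5\to L^2_4$ be the linearization of (2.3) at a configuration $x$, together with the gauge-fixing operator $(b,\psi)\mapsto d^*b-i\operatorname{Im}\langle\psi,\Phi\rangle$.

**Lemma 2.8.**

1. *At the vacuum on $W$, the operator $\mathcal D_x$ is invertible.*
2. *On every $V$ modelled on $W$, it is Fredholm. Its index $\operatorname{ind}V$ does not depend on $x$ or on the data.*
3. $\operatorname{ind}(V_1\#V_2)=\operatorname{ind}V_1+\operatorname{ind}V_2+1$.

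*Proof.* (1) Identify $b$ with $\tau=\rho(b)\Phi_0\in S^-$. Identify $i\mathbb R\oplus i\mathfrak{su}(S^+)$ with $S^+$ by evaluation on $\Phi_0$. We have
$$D\tau=\rho(d^+b)\Phi_0+(d^*b)\Phi_0-2\nabla_b\Phi_0,$$
so the operator becomes
$$(\psi,\tau)\longmapsto(D\tau-\psi+2\nabla_b\Phi_0,\ D\psi+\tau).$$
Without the term $2\nabla_b\Phi_0$, it is self-adjoint with square $D^2+1$. It then has an $L^2$ inverse of norm at most $1$. The omitted term has norm at most $\frac14$. Elliptic regularity in bounded geometry completes the proof.

(2) Outside a compact set, $\mathcal D_x$ differs from the vacuum operator by a zeroth-order term in $L^2_5$. Such a term is a compact operator. Patch an interior parametrix with the inverse from (1). The spaces of data and of configurations are connected, so the index is constant.

(3) Choose metrics and configurations that are standard cylindrical, with zero spinor, near the gluing spheres. Cutting $V_1\sqcup V_2$ along these spheres and regluing crosswise gives $(V_1\#V_2)\sqcup S^4$. Rotate the pair of sections through a right angle along the two necks. This identifies the function spaces, and it intertwines the operators up to a compactly supported zeroth-order term. Finally, $\operatorname{ind}S^4=-1$. ∎

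If $V$ is noncompact, then $\Phi\not\equiv0$ and $\mathcal G$ acts freely. The operator $d^*d+|\Phi|^2$ is invertible, because $|\Phi|\to1$. This gives the usual slices.

With slices and the Fredholm property available, transversality follows from unique continuation and the Sard–Smale theorem exactly as on closed manifolds [Mo]. Thus a generic perturbation of $\eta$, supported in a prescribed ball, makes the space of irreducible monopoles a manifold of dimension $\operatorname{ind}V$. The same holds for paths of data.

**Proposition 2.9.** *Let $V=W$ if $W$ is connected, and $V=W_1\#W_2$ if $W=W_1\sqcup W_2$. Then every choice of data on $V$ admits a monopole.*

*Proof for connected $W$.* For the standard data, Lemma 2.1(3) shows that every monopole has $e=0$. The gauge transformation $\bar\alpha$ then carries it to the vacuum, which is regular by Lemma 2.8.

Suppose some data admit no monopole. Join them to the standard data by a generic path. By Proposition 2.7, the monopoles over the path form a compact $1$-manifold with exactly one boundary point. This is impossible. ∎

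The case of a connected sum is proved in Section 3.1.

### 2.4 Proof of Theorem 1.5

We first describe a shrinking neck. Suppose $V_1,V_2$ have metrics which are flat on coordinate balls $\{r\le2\}$ about points $p_1,p_2$. Here $r=|z|$, with $z$ a quaternionic coordinate. Let $\zeta(r)$ equal $1$ for $r\le\frac12$ and $0$ for $r\ge1$. Multiply both metrics by $u^2$, where
$$u=1+\varepsilon^2\zeta(r)/r^2.\tag{2.7}$$
The map $z\mapsto\varepsilon^2\bar z/r^2$ is an isometry near $r=\varepsilon$. It glues the two regions $\{r\ge\varepsilon\}$ into a metric $g_\varepsilon$ on $V_1\#V_2$. On these regions $1\le u\le2$. Since $r^{-2}$ is harmonic, the scalar curvature of $g_\varepsilon$ is bounded independently of $\varepsilon$.

Now suppose $W=V_1\#V_2$, where each $V_i$ is either noncompact or closed with $b^+>0$. Both summands are modelled on $W$. Choose data on them with flat metric and $\eta=0$ on $\{r\le2\}$, and with $\eta$ generic elsewhere. Then all their monopoles are irreducible and regular. For a closed summand, irreducibility uses $b^+>0$.

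By Proposition 2.9, the glued data on $W$ admit a monopole for every small $\varepsilon$. Its spinor is uniformly bounded by (2.4). Apply Lemma 2.6 to the neck $N=\{r\le2\}$, which has $H^2(N)=0$ and uniformly bounded volume. We obtain uniform bounds on the curvature in $L^2$ on compact sets, including $N$, and on the energy outside a compact set.

The proof of Proposition 2.7 uses only these bounds and Lemma 2.5. It therefore gives a limit as $\varepsilon\to0$ on each $V_i\setminus\{p_i\}$, differing from the vacuum by an element of $L^2_5$ at infinity. The gauge transformations in that proof extend over the deleted balls because $\pi_3(S^1)=0$.

Near $p_i$ the limiting spinor is bounded and the curvature lies in $L^2$. A point has zero capacity, so the curvature is closed as a current across $p_i$. It thus has a coclosed primitive in $L^2_1$. The punctured ball is simply connected, so this primitive is the connection form in some gauge. The bounded spinor solves the Dirac equation weakly across $p_i$, and bootstrapping makes the solution smooth. The gauge change is null-homotopic and can be cut off.

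Each $V_i$ therefore carries a regular irreducible monopole, so $\operatorname{ind}V_i\ge0$. By Lemma 2.8, however,
$$\operatorname{ind}V_1+\operatorname{ind}V_2=\operatorname{ind}W-1=-1.$$
This is a contradiction. ∎

### 2.5 Proof of Theorem 1.6

Put $n=\Sigma\cdot\Sigma$. Blow up $W$, or $W_1$, symplectically in $n$ small balls. This preserves geometric boundedness and (R). Tube $\Sigma$ to the exceptional spheres, oriented so that $|c_1\cdot\Sigma|$ increases by $n$. The new surface has genus $h$ and square zero, and its class is not in the radical. So we may assume $n=0$.

Let $N=D^2\times\Sigma$ be a tubular neighbourhood. Since $[\Sigma]\notin\operatorname{Rad}(V)$, the duality criterion in the proof of Lemma 2.3 provides the form $F_1$ required in Lemma 2.6.

Give $\Sigma$ constant curvature $-1$, $0$ or $1$, and let $\mathsf A$ be its area. Give $D^2$ a metric containing a flat cylinder of circumference $1$ and length $L$, and otherwise independent of $L$. Take the product metric and $\eta=0$ on $N$, and fixed data outside $N$. By Proposition 2.9 there is a monopole for every $L$. Its spinor is bounded independently of $L$.

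Integrate (2.4) against a cutoff supported in $N$ and equal to $1$ away from a fixed collar of $\partial N$. With $s_-=\max(-s,0)$, we have
$$\tfrac s4|\Phi|^2\ge-\tfrac14|\Phi|^4-\tfrac1{16}s_-^2,\qquad2|F^+_{A^t}|^2=|\Phi|^4\quad\text{on }N.$$
Hence $2\int_N|F^+_{A^t}|^2\le C+\frac14\int_Ns_-^2$.

Put $c=c_1(V)\cdot\Sigma$. On each parallel copy of $\Sigma$, the integral of $|F_{A^t}|^2$ is at least $4\pi^2c^2/\mathsf A$. Lemma 2.6 now gives
$$\frac{4\pi^2c^2}{\mathsf A}\,L\le C+\frac14\int_Ns_-^2 .$$
If $h\le1$, the right side is bounded as $L\to\infty$, so $c=0$. If $h\ge2$, it is at most $C+\mathsf AL$, so $|c|\le\mathsf A/2\pi=2h-2$. ∎

### 2.6 Proofs of Theorems 1.2, 1.3 and 1.4

*Proof of Theorem 1.2.* The punctured manifold $W$ has nondegenerate intersection form, so (R) holds. A small sphere about one puncture splits off $\mathbb R^4$ as a connected summand. By Theorem 1.5 the other summand is closed with $b^+=0$. Thus $k=1$, and $X$ is negative definite.

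Suppose $\pi_1(X)\ne1$, and let $p\colon\widetilde W\to W$ be the universal cover. It is geometrically bounded. For $v\in\operatorname{Rad}(\widetilde W)$, summing over deck transformations gives
$$p_*v\cdot p_*v=\sum_\gamma v\cdot\gamma v=0.$$
Definiteness implies $p_*v=0$, so $p^*\omega$ satisfies (R). But $\widetilde W$ has at least two punctures, and a sphere about one of them splits it into two noncompact summands. This contradicts Theorem 1.5.

Hence $X$ is simply connected. Its intersection form is diagonal by Donaldson's theorem [DK], and Freedman's classification [FQ] gives its homeomorphism type. ∎

*Proof of Theorem 1.3.* If $d>0$, the intersection form is nondegenerate. Theorem 1.6 applied to the zero section gives the inequality.

Conversely, for $d=0$ take the product with $\mathbb C$. For $d<0$ the standard form has a convex conical end. For $0<d\le2h-2$ the disc bundle is a Stein domain [Go], and its completion has such an end. A form with a convex conical end is geometrically bounded. ∎

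*Proof of Theorem 1.4.* Let $\mathsf K$ be the connected sum of two copies of the positive untwisted Whitehead double of the right-handed trefoil. Its Alexander polynomial is $1$, so it bounds a topologically flat disc in the $4$-ball [FQ].

Each summand has a Legendrian representative with $tb=1$ [GS, Ch. 11], so $\mathsf K$ has one with $tb=3$. Attaching a $2$-handle to a ball along $\mathsf K$ with framing $2$ therefore gives a Stein domain [El, Go]. Its completion $W_2$ is exact and geometrically bounded.

Choose two disjoint charts of $M$ and a round ball in each. Put $\mathsf K$ on the boundary of one ball and its mirror on the boundary of the other. Each knot bounds a flat disc outside its ball and inside its chart. Each ball together with a product neighbourhood of its disc is a knot trace, and has a smooth structure. The complement of the two traces is connected and noncompact. Quinn's theorem [FQ, §8.2] therefore extends these smooth structures to $M$. Call the result $W_1$.

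For either orientation of $W_1$, one of the two balls $U$ has the following property. The knot on the oriented boundary of $W_1\setminus\operatorname{int}U$ is $\mathsf K$, and it bounds a smooth disc there. Form $W_1\#W_2$ by replacing the $0$-handle of $W_2$ with $W_1\setminus\operatorname{int}U$. The disc and the core of the $2$-handle form a smooth sphere. Since the disc lies in a chart, this sphere has square $2$.

A geometrically bounded form on $W_1$ would satisfy (R), because $\operatorname{Rad}(M)=0$. The sphere would then contradict Theorem 1.6. ∎

## 3 Connected sums and smoothing

### 3.1 Proof of Proposition 2.9 for connected sums

Let $V=W_1\#W_2$, with the metric $g_\varepsilon$ of (2.7) formed in the Darboux balls. Conditions on $r$ refer to both sides, and $\{r\ge3\}$ includes everything outside these balls. By Lemma 2.8, $\operatorname{ind}V=1$. We show that the relative phase of the two vacua has odd degree on the space of monopoles.

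Step 1: *An explicit monopole.* By conformal covariance, $u^{-3/2}\Phi_0$ on either side is harmonic for $g_\varepsilon$. It continues through the neck. On the shell $\{\frac14\le r\le\frac12\}$ of the other side it is $O(\varepsilon^3)$ with all derivatives. Cut it off there, and let $\Phi_*$ be the sum of the two resulting spinors.

The spinor $D\Phi_*$ is $O(\varepsilon^3)$ and is supported on the two shells, where $|\Phi_*|$ is close to $1$. So there is a unique small $1$-form $a_*$, supported on the shells, with $\rho(a_*)\Phi_*=-D\Phi_*$. Add it to the glued vacuum connection to obtain $A_*$, and put
$$\eta_\varepsilon=\tfrac12F_{A_*^t}-\rho^{-1}q(\Phi_*).$$
Then $x_*=(A_*,\Phi_*)$ is a monopole for $(g_\varepsilon,\eta_\varepsilon)$, and these data are standard on $\{r\ge1\}$. By (2.4), the spinors of all monopoles for these data are bounded independently of $\varepsilon$.

Step 2: *A gauge on the neck.* The region $N=\{r\le4\}$ is conformal to a cylinder $[-L,L]\times S^3$. Let $x_*+(a,\phi)$ be a monopole. Choose a gauge in which $a$ is coclosed on this cylinder, with zero normal component at the boundary. On $N$ this gauge is unique up to a constant.

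Write $a=a_{S^3}+a_t\,dt$. The Bochner formula on the cylinder gives $\|da\|^2=\|\nabla a\|^2+2\|a_{S^3}\|^2$, and $a_t$ has mean zero on every sphere. The Sobolev inequality on the cylinder and conformal invariance give
$$\|a\|_{L^4(N)}\le C\|da\|_{L^2(N)}.\tag{3.1}$$
Here and below, $C$ does not depend on $\varepsilon$ or on the parameters $\delta,\kappa$ of Step 3. Put
$$\nu=\|a\|_{L^4(N)}+\|da\|_{L^2(N)}+\|\phi\|_{L^4(N)}+\|\nabla_{A_*}\phi\|_{L^2(N)}.$$

Step 3: *Comparison with the vacuum.* Fix a small $\kappa>0$. For $\delta<\kappa$, take a logarithmic cutoff $\chi$ that vanishes for $r\le\delta^2$ and equals $1$ for $r\ge\delta$. Then $\|d\chi\|_{L^4}\to0$ as $\delta\to0$. Consider the configuration $y=(\chi a,\Phi_0+\chi\phi)$ on $W$.

Its failure to solve the standard equations has three sources.

- The derivative of $\chi$ contributes at most $C\|d\chi\|_{L^4}\nu$ in $L^2$.
- The quadratic terms on $\{r\le\delta\}$ contribute at most $C\delta\nu$, since $\phi$ is bounded.
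- The difference between $(g_\varepsilon,x_*)$ and $(g,\text{vacuum})$ on $\{r\ge\delta^2\}$ contributes $o(1)\nu$ as $\varepsilon\to0$.

Choose $\delta$, and then $\varepsilon$, small. Lemma 2.1(3) gives
$$\int_We(y)\le\kappa^2\nu^2.\tag{3.2}$$

On $\{r\le\delta\}$ we have $|d^+a|\le C|\phi|$ and $\|\phi\|_{L^2}\le C\delta\nu$. Since $\|da\|^2_{L^2(V)}=2\|d^+a\|^2_{L^2(V)}$, (3.1) and (3.2) give
$$\|da\|_{L^2(V)}+\|a\|_{L^4(N)}\le C\kappa\nu.$$

Next, $D_{A_*}\phi=-\rho(a)\Phi$. The scalar curvature and $F_{A_*^t}$ are uniformly bounded. The Weitzenböck formula with a cutoff therefore controls $\nabla\phi$ on $\{r\le3\}$, and (3.2) controls it on $\{3\le r\le4\}$. The Sobolev constant of $N$ is uniform, because each half is uniformly bi-Lipschitz to a flat annulus. Thus $\nu\le C\kappa\nu+C\|\phi\|_{L^2(N)}$. For small $\kappa$,
$$\nu\le C\|\phi\|_{L^2(N)}\le C.\tag{3.3}$$
By (3.2) and Lemma 2.4, every monopole now satisfies $|\alpha|\ge\frac12$ on $\{r\ge3\}$.

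Step 4: *The phase.* Let $\mathcal U$ be the open set of configurations with $\alpha\ne0$ on $\{r\ge3\}$. Let $O_1,O_2$ be the two shells $\{3\le r\le4\}$. In the gauge of Step 2, let $\theta_i\in\mathbb R/2\pi\mathbb Z$ be the mean over $O_i$ of a branch of $\arg\alpha$. Then
$$\vartheta=e^{i(\theta_1-\theta_2)}$$
is a smooth gauge-invariant function on $\mathcal U$.

Suppose a monopole has $\vartheta=1$. After a constant gauge transformation, both means vanish. By (3.2), the bound on $a$ and the Poincaré inequality, $\|\phi\|_{L^2(O_i)}\le C\kappa\nu$. The same two bounds give $\|\nabla(\chi\phi)\|_{L^2}\le C\kappa\nu$ on each ball $\{r\le4\}\subset W_i$. The Poincaré inequality on these balls, and the estimate on $\{r\le\delta\}$, yield $\|\phi\|_{L^2(N)}\le C\kappa\nu$.

For small $\kappa$, (3.3) now forces $\nu=0$. Then $e(y)=0$ by (3.2), so the monopole is gauge equivalent to $x_*$.

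Steps 2–4 apply also to a solution of the linearized equations at $x_*$ that is annihilated by $d\vartheta$. One replaces $e$ and $f$ by their quadratic parts at the vacuum. These satisfy Lemma 2.1(3), as one sees by scaling the perturbation to zero. The conclusion is that such a solution is tangent to the gauge orbit. Since the index is $1$, the monopole $x_*$ is regular, and $d\vartheta$ is nonzero on the tangent line to the moduli space at $x_*$.

Step 5: *The count.* Fix such an $\varepsilon$, and suppose some data on $V$ admit no monopole. Join them to $(g_\varepsilon,\eta_\varepsilon)$ by a path, and perturb the path slightly to make it generic. By Proposition 2.7 and Step 4, the initial monopoles form a closed $1$-manifold $\mathcal M_0\subset\mathcal U/\mathcal G$ on which $\vartheta$ has odd degree. It is the whole boundary of the compact surface $\mathcal M$ of monopoles over the path.

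By confinement, there are distant points $z_i\in W_i$ at which $\alpha\ne0$ for all monopoles in $\mathcal M$. Choose a path $\gamma$ from $z_1$ to $z_2$ that crosses the neck once. The phase $\vartheta'$ of
$$\alpha(z_1)\overline{\alpha(z_2)}\exp\Big(-\int_\gamma a\Big)$$
is gauge invariant and defined on all of $\mathcal M$. So $\vartheta'$ has even degree on $\mathcal M_0$.

On $\mathcal U$, however, $\vartheta'/\vartheta$ has a continuous gauge-invariant logarithm. It is a signed sum of the integrals of $a'$ along the outer parts of $\gamma$, the integral of $a$ along $\gamma\cap N$ in the neck gauge, and the deviations of $i\arg\alpha$ from its means at the two points of $\gamma\cap\partial N$. Thus $\vartheta$ and $\vartheta'$ have the same degree on $\mathcal M_0$, a contradiction. ∎

### 3.2 Smoothing the geometry

**Proposition 3.1.** *Let $\omega$ be a geometrically bounded symplectic form on a $4$-manifold. There is a cohomologous geometrically bounded form $\omega'$, homotopic to $\omega$ through nondegenerate forms, for which all covariant derivatives of the almost complex structure and of the curvature are bounded.*

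*Proof.* The form $\omega$ is harmonic and has constant length. The Bochner formula therefore bounds $|\nabla\omega|^2$ in terms of the curvature.

By Abresch's smoothing theorem [CFG, Theorem 1.12], there is a metric $\tilde g$ uniformly equivalent to $g$, with $\nabla^{\tilde g}-\nabla^g$ bounded and with all covariant derivatives of its curvature bounded. Its unit balls have volume bounded below, so its injectivity radius is positive [CGT]. The form $\omega$ is $C^1$-bounded with respect to $\tilde g$.

Cover the manifold by normal coordinate balls of a fixed small radius, with uniformly bounded overlap. Divide them into finitely many families whose tripled balls are disjoint. Cutting off the coordinate vector fields gives finitely many vector fields with all derivatives bounded, which span the tangent spaces uniformly. Let $\varphi_t$, for $t\in\mathbb R^l$, be the composition of their flows. Put
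$$\omega'=\int\varphi_t^*\omega\;\mu(t)\,dt,$$
where $\mu$ is a smooth probability density supported near $0$.

This form is closed and cohomologous to $\omega$. By the $C^1$ bound it is uniformly close to $\omega$, so the straight path between them is nondegenerate. The maps $t\mapsto\varphi_t(p)$ are uniform submersions. A change of variables therefore moves all derivatives in $p$ onto $\mu$ and the flows, and all derivatives of $\omega'$ are bounded.

Polar decomposition with respect to $\tilde g$ gives a compatible almost complex structure with bounded derivatives. Its metric is uniformly equivalent to $\tilde g$ and has bounded derivatives. So it is complete, and it has positive injectivity radius by [CGT]. ∎

## References

[Ba] S. Bauer, A stable cohomotopy refinement of Seiberg–Witten invariants: II, *Invent. Math.* 155 (2004).

[CFG] J. Cheeger, K. Fukaya, M. Gromov, Nilpotent structures and invariant metrics on collapsed manifolds, *J. Amer. Math. Soc.* 5 (1992).

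[CGT] J. Cheeger, M. Gromov, M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, *J. Differential Geom.* 17 (1982).

[DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.

[El] Y. Eliashberg, Topological characterization of Stein manifolds of dimension $>2$, *Internat. J. Math.* 1 (1990).

[FQ] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton, 1990.

[GT] F. Gironella, L. Toussaint, Examples of symplectic non-leaves, arXiv:2106.02618.

[Go] R. Gompf, Handlebody construction of Stein surfaces, *Ann. of Math.* 148 (1998).

[GS] R. Gompf, A. Stipsicz, *4-Manifolds and Kirby Calculus*, AMS, 1999.

[Gre] R. Greene, Complete metrics of bounded curvature on noncompact manifolds, *Arch. Math.* 31 (1978).

[Gro] Y. Groman, Symplectic excision and distance rigidity, *SIGMA* (2026), 066, arXiv:2602.08969.

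[Gv] M. Gromov, *Partial Differential Relations*, Springer, 1986.

[IMT] N. Iida, A. Mukherjee, M. Taniguchi, An adjunction inequality for the Bauer–Furuta type invariants, with applications to sliceness and 4-manifold topology, preprint, 2021.

[KMT] D. Kotschick, J. Morgan, C. Taubes, Four-manifolds without symplectic structures but with nontrivial Seiberg–Witten invariants, *Math. Res. Lett.* 2 (1995).

[KM94] P. Kronheimer, T. Mrowka, The genus of embedded surfaces in the projective plane, *Math. Res. Lett.* 1 (1994).

[KM97] P. Kronheimer, T. Mrowka, Monopoles and contact structures, *Invent. Math.* 130 (1997).

[KM07] P. Kronheimer, T. Mrowka, *Monopoles and Three-Manifolds*, Cambridge, 2007.

[LM] P. Lisca, G. Matić, Stein 4-manifolds with boundary and contact structures, *Topology Appl.* 88 (1998).

[Mo] J. Morgan, *The Seiberg–Witten Equations and Applications to the Topology of Smooth Four-Manifolds*, Princeton, 1996.

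[Sa] D. Salamon, Removable singularities and a vanishing theorem for Seiberg–Witten invariants, *Turkish J. Math.* 20 (1996).

[Ta] C. Taubes, The Seiberg–Witten invariants and symplectic forms, *Math. Res. Lett.* 1 (1994).
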